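\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\FO}{\mathrm{FO}}
\newcommand{\Linf}{L_{\infty\omega}}
\newcommand{\Qk}{\mathbf{Q}_k}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\Tree}{\mathfrak{T}}
\newcommand{\rt}{\langle\rangle}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\claim}[1]{\medskip\par\noindent\textbf{Claim #1:}\ }
\newcommand{\claimproof}[1]{\medskip\par\emph{Proof of Claim #1:}\ }

\title{First-order logic is the only finitely generated logic\\ with interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the question whether first-order logic has a proper extension by finitely many generalized quantifiers that satisfies Craig's interpolation theorem, or at least Beth's definability theorem. Under the usual convention that quantifiers relativise, we show that it has none. The same holds for any family of quantifiers of bounded arity. More precisely, given a quantifier $Q$ that is not first-order definable and a number $k$, we construct an implicit definition in $\FO(Q)$ that cannot be made explicit with the help of all quantifiers of arity at most $k$. If $Q$ separates two partially isomorphic structures, then infinitary connectives do not help either. The proofs are in ZFC and make no further assumption on $Q$.
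\end{abstract}

\section{Introduction}

A generalized quantifier enlarges a logic in the way that a new operation enlarges an algebra of relations. It takes definable relations as input, and the only requirement on it is invariance under isomorphism \cite{Lin66}. Familiar examples are ``there are infinitely many'', ``there are at least $\aleph_\alpha$ many'' (written $Q_\alpha$), and ``this linear order has cofinality $\omega$''. A logic is \emph{finitely generated} if it is obtained from first-order logic ($\FO$) by adding finitely many such quantifiers.

Several good properties of $\FO$, among them compactness and axiomatisability, survive in suitable finitely generated extensions. Craig's interpolation theorem and Beth's definability theorem, in contrast, have been refuted for one extension after another. One may try to repair such a failure by adding further quantifiers. For cardinality quantifiers, the following result shows that finitely many will not do. Here $\Qk$ denotes the collection of all quantifiers of arity at most $k$.

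\begin{thm}[\cite{HL92}]\label{thm:HL}
Let $\aleph_\alpha$ be regular and uncountable. For every $k$, the closure of $\FO(Q_\alpha)$ under implicit definitions is not contained in $\Linf(\Qk)$.
\end{thm}

Results of this kind leave room for a better choice of quantifiers. Is there \emph{any} finitely generated proper extension of $\FO$ with the Craig property, or with the Beth property? The search for such logics goes back to the early days of abstract model theory; see \cite{MSS76,BF85,HL95,Vaa08} for background. To the best of our knowledge, the general question has remained open. We answer it negatively.

Our strategy comes from Bogaerts, ten Cate, McLean and Van den Bussche \cite{BCMV24}, who proved that the function-preserving fragment of Tarski's relation algebra is not finitely generated. They replace every node of a cycle by interchangeable copies, choose the size of the cycle after the operations have been fixed, and let the symmetries of the copies limit what each operation can return. We treat a system of linear equations in this way, with quantifiers in the role of the operations. The main difficulty is that we know nothing about the given quantifier except that it is not first-order. We have to extract a suitable system of equations from this fact alone.

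\paragraph{Contributions}
We prove the following.
\begin{itemize}
\item If a sentence guarantees that certain locally solvable linear systems have no solution, then it gives rise to implicit definitions that quantifiers of bounded arity cannot make explicit (Section~\ref{sec:blowup}).
\item Every quantifier that is not first-order definable yields such a sentence (Section~\ref{sec:obstruction}).
\item Consequently, no proper extension of $\FO$ by quantifiers of bounded arity has the Craig property or the Beth property. Moreover, Theorem~\ref{thm:HL} extends to every quantifier that separates two partially isomorphic structures (Section~\ref{sec:main}).
\end{itemize}

\paragraph{Related Work}
The earlier negative results that we know of all restrict the quantifiers. Arguments based on the undefinability of truth apply to finitely generated logics that can characterise the natural numbers \cite{Mos68,Lin69}, and hence not to countably compact ones. Friedman \cite{Fri73} refuted Beth's theorem for cardinality logics, and Makowsky and Shelah \cite{MS79} extended his method to further logics. Caicedo ruled out interpolation for proper extensions by monadic quantifiers \cite{Cai85}, and later for a wider class that includes quantifiers on linear orders \cite{Cai90}. Hella \cite{Hel89} developed a game for quantifiers of a given arity and used it to show that various logics are not finitely generated. This line of work led to Theorem~\ref{thm:HL}. The papers \cite{Cai90} and \cite{HL92} are the closest to ours.

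Several of our tools are borrowed. Doubling the unknowns of a parity system is the construction of Cai, F\"urer and Immerman \cite{CFI92}. Its use against quantifiers of bounded arity, and the bijection argument in Claim~5 below, follow Hella \cite{Hel89,Hel96}. Turning a failure of interpolation into a failure of Beth's theorem by means of a tree of structures is an idea from \cite{Fri73,MS79,HL92}. The finite systems in Lemma~\ref{lem:finite} are Tseitin's \cite{Tse68}, and the case distinction at the end of Section~\ref{sec:obstruction} is Lindstr\"om's \cite{Lin69}. The principal new ingredient is Lemma~\ref{lem:karp}, which converts an arbitrary back-and-forth system into a locally solvable \emph{linear} system whose solutions yield isomorphisms.

\section{Preliminaries}

\paragraph{Generalized quantifiers}
Signatures are finite and consist of relation symbols of positive arity. Structures are nonempty and may have any cardinality. A \emph{quantifier} of type $(k_1,\dots,k_m)$, where $m\geq 0$, is an isomorphism-closed class $Q$ of structures $(D,R_1,\dots,R_m)$ with $R_j\subseteq D^{k_j}$. Its \emph{arity} is $\max(1,k_1,\dots,k_m)$. It is \emph{$\FO$-definable} if it is the class of models of an $\FO$-sentence.

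For a collection $\cQ$ of quantifiers, the logic $\FO(\cQ)$ extends $\FO$ with the formulas
\[ Q\,y;\bar y_1;\dots;\bar y_m\,(\psi_0;\psi_1;\dots;\psi_m) \qquad (Q\in\cQ), \]
where $y$ is bound in $\psi_0$ and the $k_j$-tuple $\bar y_j$ is bound in $\psi_j$. Given values for the remaining variables, this formula is true if the set $D$ defined by $\psi_0$ is nonempty and $(D,R_1,\dots,R_m)\in Q$, where $R_j$ is the restriction to $D$ of the relation defined by $\psi_j$. Thanks to $\psi_0$, every sentence can be \emph{relativised} to a nonempty set definable with parameters. The \emph{rank} of a formula is the nesting depth of its quantifiers, ordinary and generalized. The logic $\Linf(\cQ)$ also allows conjunctions of arbitrary sets of formulas, provided that only finitely many variables are free. A statement about $\FO(\Qk)$ or $\Linf(\Qk)$ is a statement about every choice of quantifiers of arity at most $k$.

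\paragraph{Interpolation and definability}
A logic has the \emph{Craig property} if, whenever $\phi\models\psi$ for sentences $\phi$ and $\psi$, there is a sentence $\eta$ in their common signature with $\phi\models\eta$ and $\eta\models\psi$. A sentence $\beta$ in a signature $\tau\cup\{X\}$ \emph{implicitly defines} $X$ if every $\tau$-structure has at most one expansion satisfying $\beta$. An \emph{explicit definition} for $\beta$ is a $\tau$-formula $\delta(\bar x)$ with $\beta\models\forall\bar x\,(X(\bar x)\leftrightarrow\delta(\bar x))$. A logic has the \emph{Beth property} if it contains an explicit definition for each of its implicit definitions.

\paragraph{Partial isomorphisms}
Let $A$ and $B$ be disjoint structures. A partial isomorphism from $A$ to $B$ \emph{covers} the elements of its domain and of its range. A \emph{back-and-forth system} is a nonempty set $\cF$ of partial isomorphisms such that, for all $p\in\cF$ and $w\in A\cup B$, some extension of $p$ in $\cF$ covers $w$. If there is one, $A$ and $B$ are \emph{partially isomorphic}. A quantifier \emph{separates} two structures if it contains exactly one of them. We use the Ehrenfeucht--Fra\"iss\'e theorem in the following form.

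\begin{thm}[see {\cite[Chapter II]{BF85}}]\label{thm:EF}
Let $Q$ be a quantifier that is not $\FO$-definable. For every $n$ there are disjoint structures $A\in Q$ and $B\notin Q$, and nonempty sets $\cF_0,\dots,\cF_n$ of partial isomorphisms from $A$ to $B$, such that for all $l<n$, $p\in\cF_{l+1}$ and $w\in A\cup B$, some extension of $p$ in $\cF_l$ covers $w$.
\end{thm}

\section{Quantifiers of bounded arity cannot detect unsolvability}
\label{sec:blowup}

We first explain how a structure presents a system of constraints over the two-element field $\Ftwo$. Let $\sigma$ be a signature that contains unary symbols $Z,I$ and binary symbols $S,T,V$, and let $A$ be any $\sigma$-structure. The elements of $Z$ are called \emph{unknowns} and those of $I$ \emph{constraints}. The \emph{scope} of a constraint $i$ is $Z_i=\{z\in Z\mid S(i,z)\}$. An \emph{entry} of $i$ is an element $t$ with $T(i,t)$. It \emph{represents} the vector in $\Ftwo^{Z_i}$ whose value at $z$ is $1$ if and only if $V(t,z)$. The \emph{table} $T_i$ is the set of vectors represented by entries of $i$.

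An assignment $g\colon Z\to\Ftwo$ \emph{satisfies} $i$ if $g\res Z_i\in T_i$. Assignments are arbitrary functions and need not be represented in $A$. We call $A$
\begin{itemize}
\item \emph{solvable} if some assignment satisfies all constraints;
\item \emph{affine} if each $T_i$ is a coset of a subgroup of $\Ftwo^{Z_i}$;
\item \emph{$n$-flexible}, for $n\leq\omega$, if the following holds for all finite $J\subseteq I$ and $Y\subseteq Z$ with $|J|+|Y|<n$: whenever $g$ satisfies all constraints in $J$, and $i\in I$, there is an assignment that satisfies $i$ and agrees with $g$ on $Y\cup\bigcup_{j\in J}Z_j$.
\end{itemize}
In the last item we refer to the unknowns in $Y\cup\bigcup_{j\in J}Z_j$ as \emph{frozen}.

A $\sigma$-sentence $\theta$ is an \emph{obstruction} if it has no solvable model, but has an affine $n$-flexible model for every finite $n$. It is a \emph{strong obstruction} if, moreover, it has an affine $\omega$-flexible model. The aim of this section is the following theorem.

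\begin{thm}\label{thm:blowup}
Let $\theta\in\FO(\cQ)$ be an obstruction and let $k\geq1$. There is a sentence $\beta\in\FO(\cQ)$ that implicitly defines a unary relation and has no explicit definition in $\FO(\Qk)$. If $\theta$ is a strong obstruction, then $\beta$ has no explicit definition in $\Linf(\Qk)$.
\end{thm}

The proof compares an affine system with its homogeneous version, which is always solvable. For affine $A$, write $T_i=c_i+H_i$, where $H_i$ is a subgroup and $c_i$ is a fixed member of $T_i$. For $e\in\Ftwo$, say that $g$ \emph{$e$-satisfies} a set $J$ of constraints if $g\res Z_i\in ec_i+H_i$ for all $i\in J$.

\begin{lem}\label{lem:extend}
Let $A$ be affine and $n$-flexible, let $e\in\Ftwo$, and let $J\subseteq J'\subseteq I$ and $Y\subseteq Z$ be finite with $|J'|+|Y|\leq n$. If $g$ $e$-satisfies $J$, then some $g'$ $e$-satisfies $J'$ and agrees with $g$ on $Y\cup\bigcup_{j\in J}Z_j$.
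\end{lem}

\begin{proof}
For $e=1$, add the constraints of $J'\setminus J$ one at a time, using flexibility. In particular, starting from the empty set, we find an assignment $g_1$ that $1$-satisfies $J'$. For $e=0$, apply the first case to $g+g_1$ and add $g_1$ to the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Let $\tau$ extend $\sigma$ with a unary symbol $P$, a binary symbol $C$, and two $(k+2)$-ary symbols $B$ and $R$. We write $\bar x$ for $(x_0,\dots,x_k)$. The \emph{base} of a $\tau$-structure is the $\sigma$-structure induced on $P$. Unknowns, constraints, scopes and tables always refer to the base. A \emph{copy} of an unknown $z$ is an element $w$ with $C(z,w)$, and a \emph{block} of a constraint $i$ is a tuple $\bar x$ with $B(i,\bar x)$.

Let $X$ be a new unary symbol, and consider the following conditions.
\begin{enumerate}
\item[(a)] $P$ is nonempty and the base satisfies $\theta$.
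\item[(b)] Every unknown has exactly two copies, and exactly one of them is in $X$.
\item[(c)] For every constraint $i$, block $\bar x$ of $i$, and $z\in Z_i$, exactly one copy $w$ of $z$ satisfies $R(\bar x,w)$.
\end{enumerate}
The \emph{$X$-pattern} of a block $\bar x$ of $i$ is the vector in $\Ftwo^{Z_i}$ whose value at $z$ is $0$ if the copy given by (c) is in $X$, and $1$ otherwise. We define two sentences of $\FO(\cQ)$:
\begin{itemize}
\item $\chi_0$ says that (a)--(c) hold and every constraint has a block whose $X$-pattern is zero;
\item $\chi_1$ says that (a)--(c) hold and, for every constraint $i$, the $X$-pattern of every block of $i$ is represented by an entry of $i$.
\end{itemize}
Everything here except (a) is first-order.

\claim{1} No $\tau$-structure has both an expansion satisfying $\chi_0$ and an expansion satisfying $\chi_1$.

\claimproof{1} Suppose that $X$ witnesses $\chi_0$ and $X'$ witnesses $\chi_1$. Put $g(z)=0$ if $X$ and $X'$ contain the same copy of $z$, and $g(z)=1$ otherwise. Given a constraint $i$, take a block of $i$ whose $X$-pattern is zero. Its $X'$-pattern is $g\res Z_i$, which therefore belongs to $T_i$. So the base is a solvable model of $\theta$, a contradiction. This proves Claim~1.

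\medskip
Let $E$ be a new binary symbol, and let $\chi_e^{u}$ be the relativisation of $\chi_e$ to $\{v\mid E(u,v)\}$. Our implicit definition is
\[ \beta\;:=\;\forall u\,\bigl(\exists v\,E(u,v)\land(X(u)\to\chi_0^{u})\land(\neg X(u)\to\chi_1^{u})\bigr). \]

\claim{2} $\beta$ implicitly defines $X$.

\claimproof{2} Suppose that two expansions of the same structure satisfy $\beta$ and disagree at $u$. Then the $\tau$-structure induced on $\{v\mid E(u,v)\}$ contradicts Claim~1. This proves Claim~2.

\medskip
We now build models of $\beta$. Let $n\leq\omega$ and let $A$ be an affine $n$-flexible model of $\theta$. Let $M$ be the disjoint union of the domain of $A$, the set $Z\times\Ftwo$, and the set of all triples $(i,j,h)$ with $i\in I$, $0\leq j\leq k$ and $h\in H_i$. We call $(i,j,h)$ a \emph{share} of $i$ in \emph{position} $j$. For $e\in\Ftwo$, let $M^e$ be the following $\tau$-structure with domain $M$.
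\begin{itemize}
\item $P$ is the domain of $A$, and the relations of $\sigma$ are those of $A$.
\item $C$ consists of the pairs $(z,(z,b))$.
\item $B$ consists of the tuples $(i,(i,0,h_0),\dots,(i,k,h_k))$.
\item $R$ consists of the tuples $((i,0,h_0),\dots,(i,k,h_k),(z,b))$ such that $z\in Z_i$ and
\[ b=ec_i(z)+h_0(z)+\dots+h_k(z). \]
\end{itemize}
Put $X_0=Z\times\{0\}$. In $M^e$, the $X_0$-patterns of the blocks of $i$ are exactly the members of $ec_i+H_i$. Hence $(M^e,X_0)\models\chi_e$ for both values of $e$.

A \emph{shift} $\gamma$ consists of an assignment $g\colon Z\to\Ftwo$ and vectors $d_{i,j}\in H_i$ for $i\in I$ and $0\leq j\leq k$. It permutes $M$ by fixing $A$ pointwise and sending
\[ (z,b)\mapsto(z,b+g(z)),\qquad (i,j,h)\mapsto(i,j,h+d_{i,j}). \]
Every shift preserves all relations other than $R$, in both directions. We say that $\gamma$ is \emph{$e$-correct} on a set $F\subseteq M$ if
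\begin{equation}\label{eq:correct}
g\res Z_i=ec_i+d_{i,0}+\dots+d_{i,k}
\end{equation}
for every constraint $i$ that has a share in $F$. Adding \eqref{eq:correct} to the equation that defines $R$, we see that a shift that is $(e+e')$-correct on $F$ restricts to a partial isomorphism from $M^e$ to $M^{e'}$ with domain $F$.

\claim{3} Let $F\subseteq F'\subseteq M$ be finite, with $|F'\setminus F|\leq k$ and $|F'|\leq n$. If $\gamma$ is $e$-correct on $F$, then some shift $\gamma'$ is $e$-correct on $F'$ and agrees with $\gamma$ on $F'$.

\claimproof{3} Let $J$ and $J'$ be the sets of constraints with a share in $F$ and in $F'$, respectively. Let $Y$ be the set of unknowns with a copy in $F'$. Then $|J'|+|Y|\leq n$, and $g$ $e$-satisfies $J$. Take $g'$ from Lemma~\ref{lem:extend}.

Let $i\in J'\setminus J$. At most $k$ shares of $i$ lie in $F'$, so one of the $k+1$ positions, say $j$, is not used by any of them. Since $g'\res Z_i\in ec_i+H_i$, we can change $d_{i,j}$ within $H_i$ so that \eqref{eq:correct} holds for $g'$ and $i$. Do this for each $i\in J'\setminus J$, keep all other vectors, and let $\gamma'$ be the resulting shift. For $i\in J$, equation \eqref{eq:correct} still holds, since $g'$ and $g$ agree on $Z_i$. The shifts $\gamma'$ and $\gamma$ agree on the copies in $F'$ because $g'$ and $g$ agree on $Y$, and on the shares in $F'$ by the choice of the positions. This proves Claim~3.

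\medskip
Next, we arrange copies of $M^0$ and $M^1$ in a tree. Let $M^*$ be the set of finite sequences over $M$, with root $\rt$. For $e\in\Ftwo$, define $\varepsilon^e\colon M^*\to\Ftwo$ by
\[ \varepsilon^e(\rt)=e,\qquad \varepsilon^e(sm)=\begin{cases}0&\text{if } m\in X_0,\\ 1&\text{otherwise.}\end{cases} \]
Let $\Tree^e$ be the structure with domain $M^*$ in which $E$ consists of the pairs $(s,sm)$ and in which, for each $s$, the map $m\mapsto sm$ is an isomorphism from $M^{\varepsilon^e(s)}$ onto the $\tau$-structure induced on the children of $s$. The relations of $\tau$ contain no other tuples. Interpret $X$ as $\{s\mid\varepsilon^e(s)=0\}$. Then the children of each $s$ form a copy of $(M^{\varepsilon^e(s)},X_0)$, so this expansion of $\Tree^e$ satisfies $\beta$. The root belongs to $X$ for $e=0$, but not for $e=1$.

A \emph{tree shift} $\Gamma$ is a family $(\gamma_s)_{s\in M^*}$ of shifts. It permutes $M^*$ by
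\[ \Gamma(\rt)=\rt,\qquad \Gamma(sm)=\Gamma(s)\,\gamma_s(m), \]
and this permutation is an automorphism of $(M^*,E)$. For finite $D\subseteq M^*$, let $D_s$ be the set of all $m$ such that $sm$ is a prefix (not necessarily proper) of a member of $D$. Note that $|D_s|\leq|D|$. We call $\Gamma$ \emph{correct on $D$} if, for every $s$, the shift $\gamma_s$ is $(\varepsilon^0(s)+\varepsilon^1(\Gamma(s)))$-correct on $D_s$. Since the relations of $\tau$ hold only among siblings, such a $\Gamma$ restricts to a partial isomorphism from $\Tree^0$ to $\Tree^1$ with domain $D$.

\claim{4} Let $D\subseteq D'\subseteq M^*$ be finite, with $|D'\setminus D|\leq k$ and $|D'|\leq n$. If $\Gamma$ is correct on $D$, then some tree shift $\Gamma'$ is correct on $D'$ and agrees with $\Gamma$ on $D'$.

\claimproof{4} For each $s$ we have $|D'_s\setminus D_s|\leq k$ and $|D'_s|\leq n$. Apply Claim~3 to $\gamma_s$ and $D_s\subseteq D'_s$, with $e=\varepsilon^0(s)+\varepsilon^1(\Gamma(s))$, to obtain $\gamma'_s$. By induction on length, the resulting tree shift $\Gamma'$ agrees with $\Gamma$ on all prefixes of members of $D'$. If $D'_s$ is nonempty, then $s$ is such a prefix. So $\Gamma'(s)=\Gamma(s)$, and the value of $e$ that we used is the required one. If $D'_s$ is empty, nothing is required. This proves Claim~4.

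\claim{5} Let $\Gamma$ be correct on a finite set $D$, let $\bar a$ be a tuple from $D$, and let $\psi$ be an $\FO(\Qk)$-formula over $\tau\cup\{E\}$ of rank $r$, where $|D|+kr\leq n$. Then
\[ \Tree^0\models\psi(\bar a)\quad\text{if and only if}\quad\Tree^1\models\psi(\Gamma\bar a). \]
If $n=\omega$, this holds for all $\Linf(\Qk)$-formulas over $\tau\cup\{E\}$.

\claimproof{5} We use induction on $\psi$, simultaneously for all $\Gamma$, $D$ and $\bar a$. The atomic case holds because $\Gamma\res D$ is a partial isomorphism. The cases of negation and of finite or infinite conjunction are immediate.

Suppose that $\psi$ begins with an ordinary or generalized quantifier. Let $\psi'(\bar a,\bar y)$ be one of the formulas to which the quantifier is applied, where $\bar y$ lists the at most $k$ variables that it binds in $\psi'$. Let $\bar b$ be any tuple of values for $\bar y$, and let $D'$ consist of $D$ and the entries of $\bar b$. Claim~4 gives a tree shift $\Gamma'$ that is correct on $D'$ and agrees with $\Gamma$ on $\bar a$ and $\bar b$. By the induction hypothesis for $\Gamma'$ and $D'$,
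\[ \Tree^0\models\psi'(\bar a,\bar b)\quad\text{if and only if}\quad\Tree^1\models\psi'(\Gamma\bar a,\Gamma\bar b). \]
Although $\Gamma'$ depends on $\bar b$, it does not occur in this equivalence. Thus the single permutation $\Gamma$ maps each relation supplied to the quantifier in $\Tree^0$ onto the corresponding relation in $\Tree^1$. This includes the set to which the quantifier is relativised. As the quantifier is invariant under isomorphism, it returns the same truth value on both sides. This proves Claim~5.

\medskip
Finally, suppose that $\delta(x)\in\FO(\Qk)$ is an explicit definition for $\beta$, of rank $r$. Carry out the construction with $n=kr+1$. The identity tree shift is correct on $D=\{\rt\}$, since every $D_s$ is empty. By Claim~5, $\delta(\rt)$ has the same truth value in $\Tree^0$ and in $\Tree^1$. But it must be true in the former and false in the latter. If $\theta$ is a strong obstruction, we take $n=\omega$, and the same contradiction arises for every $\delta\in\Linf(\Qk)$.
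\end{proof}

\section{Every proper extension contains an obstruction}
\label{sec:obstruction}

It remains to find obstructions, given a quantifier that may have nothing to do with linear algebra.

\begin{thm}\label{thm:obstruction}
If $Q$ is not $\FO$-definable, then $\FO(Q)$ contains an obstruction. If $Q$ separates two partially isomorphic structures, then $\FO(Q)$ contains a strong obstruction.
\end{thm}

Let $U_0$ and $U_1$ be new unary symbols. We write $\mathrm{Sep}$ for the $\FO(Q)$-sentence saying that $U_0$ and $U_1$ are nonempty and disjoint and that, in the signature of $Q$, the structure induced on $U_0$ belongs to $Q$ while the one induced on $U_1$ does not. We call these two structures the \emph{sides}. All we will use about an arbitrary model of $\mathrm{Sep}$ is that its sides are not isomorphic.

We start with the second assertion of the theorem. A back-and-forth system produces an isomorphism as soon as the two structures are covered by a sequence of finite sets. Such a cover can be described by a $0$-$1$ matrix in which every column has finite support and no row is zero. Being nonzero is not an affine condition, but having finite support of odd size is. The following proof turns this observation into a sentence.

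\begin{lem}\label{lem:karp}
If $Q$ separates two partially isomorphic structures, then $\FO(Q)$ contains a strong obstruction.
\end{lem}

\begin{proof}
Besides the symbols of $\mathrm{Sep}$ and the symbols $Z,I,S,T,V$, we use a unary symbol $K$ and a ternary symbol $G$. The constraints in $K$ are called \emph{strips}, and we put $G_t=\{(a,b)\mid G(t,a,b)\}$. An entry of $i$ and an entry of $i'$ \emph{agree} if the vectors that they represent coincide on $Z_i\cap Z_{i'}$. Let $\theta$ be the conjunction of $\mathrm{Sep}$ and the following first-order statements.
\begin{enumerate}
\item For every entry $t$ of a strip, $G_t$ is a partial isomorphism from the side $U_0$ to the side $U_1$.
\item If entries $t$ and $t'$ of strips agree, then $G_t\subseteq G_{t'}$ or $G_{t'}\subseteq G_t$.
\item Every $w\in U_0\cup U_1$ is a constraint. For every entry $t$ of $w$, there is a strip $i$ such that $G_{t'}$ covers $w$ for every entry $t'$ of $i$ that agrees with $t$.
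\end{enumerate}

\claim{1} $\theta$ has no solvable model.

\claimproof{1} Suppose that $g$ satisfies all constraints in a model of $\theta$. For each constraint $i$, choose an entry $t_i$ that represents $g\res Z_i$. Any two of the chosen entries agree. By (1) and (2), the maps $G_{t_i}$, for strips $i$, form a chain of partial isomorphisms. By (3), their union covers both sides. It is therefore an isomorphism between the sides, contradicting $\mathrm{Sep}$. This proves Claim~1.

\medskip
Now let $A\in Q$ and $B\notin Q$ be disjoint structures with a back-and-forth system $\cF$. Let $W$ be the union of their domains, which we take to be disjoint from $\omega$. We use the unknowns $Z=W\times\omega$ and two kinds of constraints.
\begin{itemize}
\item Each $w\in W$ is a constraint, called a \emph{row}. Its scope is $\{w\}\times\omega$, and its table consists of the vectors whose support is finite and of odd size.
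\item Each $l\in\omega$ is a strip. Its scope is $W\times\{0,\dots,l-1\}$, and its table consists of all vectors with finite support.
\end{itemize}
Each of these tables is a coset of a subgroup.

By recursion on $l$, we attach a map $p_v\in\cF$ to each vector $v\in T_l$. The only member of $T_0$ receives an arbitrary member of $\cF$. For $v\in T_{l+1}$, let $p_v\in\cF$ be an extension of $p_{v\res Z_l}$ that covers the finitely many $w$ with $v(w,l)=1$.

Form a structure whose domain is the disjoint union of $W$, $\omega$, $Z$, and a set containing one entry for each pair $(i,v)$ with $v\in T_i$. Its sides are $A$ and $B$, and $Z,I,S,T,V,K$ describe the system above. If $t$ is the entry of a strip representing $v$, then $G_t=p_v$.

This structure is an affine model of $\theta$. Indeed, $\mathrm{Sep}$ and (1) are clear. For (2), if $v\in T_l$ and $v'\in T_{l'}$ agree and $l\leq l'$, then $v=v'\res Z_l$, and so $p_v\subseteq p_{v'}$. For (3), every $v\in T_w$ has $v(w,l)=1$ for some $l$, and the strip $l+1$ is as required.

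\claim{2} This model is $\omega$-flexible.

\claimproof{2} Let $J$ and $Y$ be finite, let $g$ satisfy the constraints in $J$, and let $i$ be a constraint. We may assume that $i\notin J$. Let $g'$ agree with $g$ on the frozen unknowns and be zero elsewhere. Then $g'$ has finite support, because $Y$ is finite and every vector in a table has finite support. If $i$ is a strip, $g'$ already satisfies it. If $i$ is a row, then only finitely many unknowns in $Z_i$ are frozen, since $Z_i$ is disjoint from the other rows and meets each strip in a finite set. Changing $g'$ at one unfrozen unknown of $Z_i$, if necessary, makes the support of $g'\res Z_i$ odd. This proves Claim~2, and with it the lemma.
\end{proof}

Some quantifiers, such as ``there are infinitely many'', do not separate partially isomorphic structures. For these we use finite systems.

\begin{lem}\label{lem:finite}
Let $\rho\in\FO(Q)$ be a sentence with a unary symbol $N$. Suppose that $N$ is finite in every model of $\rho$, and that there is no finite bound on its size. Then $\FO(Q)$ contains an obstruction.
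\end{lem}

\begin{proof}
Take new symbols $Z,I,S,T,V$, new unary symbols $U$ and $O$, and a new ternary symbol $F$. Let $\theta$ say the following.
\begin{enumerate}
\item $U$ is nonempty, $\rho$ holds relativised to $U$, and $I=U\cap N$. Exactly one constraint is in $O$.
\item Every unknown lies in the scopes of exactly two constraints, and the scopes of any two distinct constraints share exactly one unknown.
\item For every entry $t$ of a constraint $i$, the relation $F(t,\cdot,\cdot)$ is the graph of an involution of $\{z\in Z_i\mid V(t,z)\}$. This involution has exactly one fixed point if $i\in O$, and none otherwise.
\end{enumerate}
In a model of $\theta$, the sets $I$ and $Z$ are finite by (1) and (2). If $g$ satisfied all constraints, then $\sum_{i\in I}\sum_{z\in Z_i}g(z)$, computed in $\Ftwo$, would be $0$ by (2) and $1$ by (3). So no model is solvable.

Given a finite $n\geq1$, take a model of $\rho$ with $|N|>n$ as the part $U$, and put one element of $N$ in $O$. Add an unknown for each two-element subset of $N$, lying in the scopes of its two members. For each constraint, add entries for all vectors of the required parity, and choose suitable involutions. The result is an affine model of $\theta$. If $|J|+|Y|<n$ and $i\notin J$, then fewer than $n$ of the at least $n$ unknowns in $Z_i$ are frozen. An unfrozen one can be used to correct the parity at $i$. Hence the model is $n$-flexible.
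\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
The second assertion is Lemma~\ref{lem:karp}. For the first, take a unary symbol $N$, binary symbols $<$ and $\Lambda$, and a ternary symbol $G$. Write $\cF_l=\{G_t\mid\Lambda(l,t)\}$. Let $\rho$ be the conjunction of $\mathrm{Sep}$ and the following first-order statements.
\begin{itemize}
\item $(N,<)$ is a linear order with a greatest element, in which every non-minimal element has an immediate predecessor.
\item For $l\in N$, the set $\cF_l$ is nonempty and consists of partial isomorphisms from the side $U_0$ to the side $U_1$.
\item If $l'$ is the immediate predecessor of $l$, then for all $p\in\cF_l$ and $w\in U_0\cup U_1$, some extension of $p$ in $\cF_{l'}$ covers $w$.
\end{itemize}
By Theorem~\ref{thm:EF}, $\rho$ has models in which $N$ is finite and arbitrarily large. If $N$ is finite in all models of $\rho$, then Lemma~\ref{lem:finite} applies. Otherwise, take a model in which $N$ is infinite. Starting from the greatest element and passing to immediate predecessors, we obtain an infinite sequence $l_0>l_1>\cdots$. Then $\bigcup_j\cF_{l_j}$ is a back-and-forth system between the sides. Since $Q$ separates the sides, Lemma~\ref{lem:karp} applies.
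\end{proof}

\section{No proper extension of bounded arity has interpolation}
\label{sec:main}

Theorems~\ref{thm:blowup} and~\ref{thm:obstruction} together give our main result. Note that $k$ may be much larger than the arity of $Q$.

\begin{thm}\label{thm:main}
Let $Q$ be a quantifier that is not $\FO$-definable, and let $k\geq1$. Some sentence of $\FO(Q)$ implicitly defines a unary relation and has no explicit definition in $\FO(\Qk)$. If $Q$ separates two partially isomorphic structures, the sentence can be chosen to have no explicit definition in $\Linf(\Qk)$.
\end{thm}

This yields a characterisation of first-order logic that involves neither compactness nor the L\"owenheim--Skolem property.

\begin{cor}\label{cor:main}
Let $\cQ$ be a collection of quantifiers of bounded arity, for instance a finite one. The following are equivalent:
\begin{enumerate}
\item $\FO(\cQ)$ has the Craig property.
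\item $\FO(\cQ)$ has the Beth property.
\item $\FO(\cQ)$ has the same expressive power as $\FO$.
\end{enumerate}
\end{cor}

\begin{proof}
If every member of $\cQ$ is $\FO$-definable, then (3) holds by induction on formulas, and (1) and (2) hold by the theorems of Craig and Beth. Suppose that some $Q\in\cQ$ is not $\FO$-definable, so that (3) fails. Let $k$ bound the arities in $\cQ$, and let $\beta(X)$ be given by Theorem~\ref{thm:main}. It shows that (2) fails. For new unary symbols $X'$ and $Y$, we have
\[ \beta(X)\land\exists!y\,Y(y)\land\exists y\,(Y(y)\land X(y))\ \models\ \beta(X')\to\exists y\,(Y(y)\land X'(y)). \]
In an interpolant, we could replace every atom $Y(y)$ by $y=x$, for a new variable $x$, and obtain an explicit definition for $\beta$. So (1) fails as well.
\end{proof}

The infinitary part of Theorem~\ref{thm:main} removes the regularity assumption from Theorem~\ref{thm:HL} and treats other standard quantifiers at the same time.

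\begin{cor}
Let $Q$ be $Q_\alpha$ for any $\alpha\geq1$, the equicardinality quantifier, or the quantifier ``has cofinality $\omega$''. For every $k$, some implicit definition in $\FO(Q)$ has no explicit definition in $\Linf(\Qk)$.
\end{cor}

\begin{proof}
Any two infinite sets are partially isomorphic. So are any two sets partitioned into two named infinite parts, and any two dense linear orders without endpoints.
\end{proof}

We also obtain a statement about operations on binary relations in the sense of \cite{BCMV24}. Such an operation $O$ assigns a binary relation on $D$ to each structure $(D,R_1,\dots,R_m)$ with binary relations, invariantly under isomorphism. Allowing $\FO$ to apply $O$ to definable relations on definable sets amounts to adding the quantifier
\[ \{(D,R_1,\dots,R_m,R')\mid R'\subseteq O(D,R_1,\dots,R_m)\}. \]
This quantifier has arity two, and it is $\FO$-definable exactly when $O$ is. Corollary~\ref{cor:main} therefore gives the following.

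\begin{cor}
The extension of $\FO$ by any family of operations on binary relations has the Beth property if and only if every operation in the family is $\FO$-definable.
\end{cor}

None of our three hypotheses can be omitted.

First, the bound on the arity is needed in Corollary~\ref{cor:main}. Start with any set $\cQ_0$. Obtain $\cQ_{j+1}$ from $\cQ_j$ by adding, for each sentence of $\FO(\cQ_j)$ and each subsignature, the class of reducts of its models as a quantifier. Then $\FO(\bigcup_j\cQ_j)$ has the Craig property, since these classes serve as interpolants.

Second, relativisation is needed. Extend $\FO$ with a single atom $u$, true exactly when the whole domain is uncountable. Every sentence $\phi$ is then equivalent to $(u\land\phi_1)\lor(\neg u\land\phi_0)$ with $\phi_0,\phi_1\in\FO$. Suppose that $\phi\models\psi$. By the L\"owenheim--Skolem and compactness theorems, $\phi_0$ entails $\psi_0$ on all structures, and $\phi_1$ entails $\psi_1$ on all structures above some finite size. First-order interpolants for these two entailments combine into an interpolant for $\phi$ and $\psi$.

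Third, the infinitary part of Theorem~\ref{thm:main} does not hold for every quantifier. The logic $\FO(Q_0)$ is contained in $L_{\omega_1\omega}$, which has the Craig property \cite{LE65}.

\section{Conclusion}

We have shown that, once first-order logic is properly extended, no supply of quantifiers of bounded arity restores interpolation or definability. The reason is the same for all quantifiers. Any expressive power beyond $\FO$ certifies the unsolvability of some locally solvable linear systems, and interchangeable copies hide this unsolvability from all quantifiers of a given arity.

Our argument does not settle the corresponding problem for the weaker $\Delta$-interpolation property. That property concerns complementary classes of reducts, whereas the classes given by $\chi_0$ and $\chi_1$ are merely disjoint.

\begin{question}
Is there a finitely generated proper extension of $\FO$ with the $\Delta$-interpolation property?
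\end{question}

Nor do we settle whether some proper extension of $\FO$ is compact and has the Craig property \cite{Fri75}. By Corollary~\ref{cor:main}, any such logic of the form $\FO(\cQ)$ must use quantifiers of arbitrarily large arity.

\end{document}
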